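\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\bP}{\mathbf P}
\newcommand{\Dg}{\Delta_{\mathfrak g}}
\newcommand{\dt}{\partial_t}
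\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\s}{\sigma}
\newcommand{\ee}{\mathfrak e}
\newcommand{\les}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title[Stochastic NLW out of equilibrium]{Stochastic nonlinear wave dynamics out of equilibrium on compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the renormalized defocusing wave equation of arbitrary odd degree $k\ge3$, forced by space-time white noise, on a compact Riemannian surface without boundary. (i)~With or without damping, we prove almost sure global well-posedness for every initial datum in $H^s\times H^{s-1}$, $s>1-\frac1{k-1}$. (ii)~In the damped case, we show that the law of each of these solutions converges to the Gibbs measure as $t\to\infty$. Both statements persist when any multiple of the Gaussian equilibrium field is added to the datum.

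Oh, Robert, and Tzvetkov constructed global solutions at Gibbs equilibrium. For general deterministic data, global existence was known only for the cubic equation in flat geometry with $s>\frac45$, and the case $k\ge5$ was left open by Gubinelli, Koch, Oh, and Tolomeo. The main ingredients are a rescaling which turns the problem into a Langevin equation with time-dependent coefficients, Jarzynski's identity, and a high-low decomposition in which the low frequencies are absorbed by the noise.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stochastic nonlinear wave equations}
Let $(\M,\mathfrak g)$ be a compact Riemannian surface without boundary and let $k\ge3$ be odd. This paper concerns the long-time behavior of real-valued solutions to
\begin{equation}\label{NLW}
\dt^2u+\nu\dt u+(1-\Dg)u+\wick{u^k}=\sqrt{1+\nu}\,\xi,\qquad (t,x)\in\R_+\times\M,
\end{equation}
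where $\xi$ is a space-time white noise and $\wick{u^k}$ is a renormalized power. We treat both the undamped equation (SNLW), $\nu=0$, and the damped equation (SDNLW), $\nu=1$. We write $\vec u=(u,\dt u)$ and $\HH^s=H^s(\M)\times H^{s-1}(\M)$.

Local well-posedness is due to Gubinelli, Koch, and Oh \cite{GKO} on the torus $\T^2$, and to Oh, Robert, and Tzvetkov \cite{ORT} on a general surface. Two ways of extending the solutions to all times have been available. The first is Bourgain's invariant measure argument \cite{Bo94}. It applies to every odd $k$, but only to SDNLW and to almost every datum with respect to the Gibbs measure; see \cite{GKOT} and \cite[Theorem 1.4]{ORT}. The second is the combination of the $I$-method with a Gronwall argument by Gubinelli, Koch, Oh, and Tolomeo \cite{GKOT}. It gives global solutions on $\T^2$ for all data in $\HH^s$, $s>\frac45$, with a double exponential bound, but only for $k=3$; see \cite{To1} for $\R^2$. The case $k\ge5$ is stated as an open problem in \cite[Remark 1.5\,(iv)]{GKOT}. On a general surface, the result for deterministic data \cite[Theorem 1.9]{ORT} is local in time for every $k$.

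As for the asymptotics of SDNLW on $\T^2$, Tolomeo \cite{To2} proved that the Gibbs measure is ergodic, and that it is the only invariant measure for which the renormalized nonlinearity is integrable. For $k=3$, Barashkov, Di Ges\`u, and Laarne \cite{BDL} recently obtained exponential relaxation in $L^2$ of the Gibbs measure. These results do not give convergence to equilibrium from a prescribed datum such as $\vec u(0)=0$.

Our aim is to prove global existence, and convergence to equilibrium when $\nu=1$, from prescribed data, for all odd $k$ and all compact surfaces.

\subsection{The Gibbs measure and the renormalization}
We use the framework of \cite{ORT}. Let $\{\varphi_n\}_{n\ge0}$ be a real orthonormal basis of $L^2(\M)$ with $-\Dg\varphi_n=\lambda_n^2\varphi_n$ and $0\le\lambda_0\le\lambda_1\le\cdots$, and set $\jb\lambda=(1+\lambda^2)^{1/2}$. A point of the phase space is written $(q,p)$, with coordinates $q_n=\jb{q,\varphi_n}$ and $p_n=\jb{p,\varphi_n}$. Let $\mu$ be the measure under which all the $\jb{\lambda_n}q_n$ and $p_n$ are independent standard Gaussians. It lives on $\HH^{-\eps}$ for every $\eps>0$.

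Fix a smooth cutoff $0\le\psi_0\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put $\bP_M=\psi_0(-M^{-2}\Dg)$, where $M\ge2$ is always a dyadic integer. Let $H_j(\,\cdot\,;\s)$ be the Hermite polynomials and
\begin{equation}\label{wick}
\s_M(x)=\int(\bP_Mq(x))^2d\mu,\qquad \wick{q^j}=\lim_{M\to\infty}H_j(\bP_Mq;\s_M(x)).
\end{equation}
The Gibbs measure is the probability measure
\[
d\rho_{k+1}\propto\exp\Big(-\frac1{k+1}\int_\M\wick{q^{k+1}}\,dx\Big)d\mu .
\]

We work on a filtered space $(\Omega,(\F_t)_{t\ge0},\PP)$ satisfying the usual conditions. The noise is $\xi=\dt B$, where $B=\sum_nB_n\varphi_n$ is a cylindrical $(\F_t)$-Wiener process on $L^2(\M)$. Let $X$ be $\F_0$-measurable with law $\mu$. Our initial data are
\begin{equation}\label{data}
\vec u(0)=\sqrt{\theta_0}\,X+h,
\end{equation}
where $\theta_0\ge0$ is a constant and $h$ is any $\F_0$-measurable random element of $\HH^s$. No moment of $h$ is assumed to be finite, and $h$ may depend on $X$. Deterministic data correspond to $\theta_0=0$. The data of \cite[Theorem 1.2]{ORT} correspond to $\theta_0=1$ and $h=0$.

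Let $\Psi$ solve the linear equation
\[
(\dt^2+\nu\dt+1-\Dg)\Psi=\sqrt{1+\nu}\,\xi,\qquad\vec\Psi(0)=\sqrt{\theta_0}\,X,
\]
and set $\s_M(t,x)=\E[(\bP_M\Psi(t,x))^2]$. As in \cite{GKO,ORT}, equation \eqref{NLW} is understood as the limit of
\begin{equation}\label{NLWM}
\begin{cases}
(\dt^2+\nu\dt+1-\Dg)u_M+H_k(u_M;\s_M(t,x))=\sqrt{1+\nu}\,\bP_M\xi,\\
\vec u_M(0)=\sqrt{\theta_0}\,\bP_MX+h.
\end{cases}
\end{equation}
The limits $\Psi^{\diamond j}=\lim_MH_j(\bP_M\Psi;\s_M(t,x))$ exist by Lemma \ref{L:Psi} below. By a solution of \eqref{NLW}, \eqref{data} we mean $u=\Psi+v$, where $v$ is a mild solution of
\begin{equation}\label{veq}
(\dt^2+\nu\dt+1-\Dg)v+\sum_{\ell=0}^k\binom k\ell\Psi^{\diamond(k-\ell)}v^\ell=0,\qquad\vec v(0)=h.
\end{equation}
Except in the formal equation \eqref{NLW}, colons always refer to \eqref{wick}.

\subsection{Global well-posedness and convergence to equilibrium}
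We can now state our main result.

\begin{theorem}\label{T1}
Let $k\ge3$ be odd, $\nu\in\{0,1\}$, $\theta_0\ge0$, and
\[
1-\frac1{k-1}<s<1.
\]
Let $h$ be an $\F_0$-measurable element of $\HH^s$. Then, almost surely, \eqref{veq} has a unique global solution $\vec v\in C(\R_+;\HH^s)$. Moreover, almost surely and for all $T,\eps>0$, the solution $u_M$ of \eqref{NLWM} exists on $[0,T]$ for large $M$, and $\vec u_M\to\vec u=\vec\Psi+\vec v$ in $C([0,T];\HH^{-\eps})$.
\end{theorem}

In particular, all data of finite energy give rise to global solutions. Theorem \ref{T1} settles the problem from \cite{GKOT} mentioned above. For $k=3$, it lowers the required regularity from $s>\frac45$ to $s>\frac12$.

\begin{theorem}\label{T2}
In the setting of Theorem \ref{T1}, let $\nu=1$. Then, for every $\eps>0$ and every $G\in C_b(\HH^{-\eps})$,
\[
\lim_{t\to\infty}\E\big[G(\vec u(t))\big]=\int G\,d\rho_{k+1}.
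\]
Furthermore, $\sup_{t\ge0}\,(\log(2+t))^{-k/2}\|\vec v(t)\|_{\HH^s}<\infty$ almost surely.
\end{theorem}

\begin{remark}
Define the \emph{temperature} $\theta(t)$ by $\theta'+\nu\theta=\frac{1+\nu}2$ and $\theta(0)=\theta_0$, that is,
\begin{equation}\label{theta}
\theta(t)=\theta_0+\tfrac t2\quad(\nu=0),\qquad\theta(t)=1+(\theta_0-1)e^{-t}\quad(\nu=1).
\end{equation}
By Lemma \ref{L:cov}, Weyl's law, and the law of large numbers, $\frac1m\sum_{n<m}\jb{\dt u(t),\varphi_n}^2$ tends to $\theta(t)$ almost surely as $m\to\infty$. Hence, if $\nu=1$ and $\theta_0\ne1$, the law of $\vec u(t)$ is singular with respect to $\rho_{k+1}$ at all times. The convergence in Theorem \ref{T2} then fails in total variation.
\end{remark}

\begin{remark}
Our argument is not pathwise, and the exceptional null set in Theorem~\ref{T1} may depend on $h$. We do not reach the local well-posedness threshold $\max(1-\frac2{k-1},\frac34-\frac1{k-1})$ of \cite{GKO,ORT}. Unlike \cite{BDL}, we give no rate of convergence.
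\end{remark}

\subsection{Scheme of the proofs and organization}
The starting point is that, for $t>0$, the rescaled field $U=\theta(t)^{-1/2}u$ solves
\begin{equation}\label{Lan0}
\dt^2U+\gamma(t)\dt U+(1-\Dg)U+\sum_{j=0}^ka_j(t,x)\,\wick{U^j}=\sqrt{2\gamma(t)}\,\xi,\qquad\gamma=\frac{1+\nu}{2\theta},
\end{equation}
with $a_k=\theta^{(k-1)/2}$. The friction and the noise in \eqref{Lan0} are in balance, even if $\nu=0$. Only the time dependence of the $a_j$ prevents a Gibbs measure from being invariant. We exploit this in two steps.

We first study the solution $W$ of \eqref{Lan0} which starts from the instantaneous Gibbs measure. Jarzynski's identity \cite{Ja} describes its law at later times up to an exponential weight, the work. We bound a small exponential moment of the work and deduce that the law of $\vec W(t)$ has a density with respect to $\mu$ which is bounded in $L^{r'}(\mu)$ for some $r'>1$. Density bounds of this kind go back to Cruzeiro \cite{Cr}, and time-dependent Gibbs measures were used for a Schr\"odinger equation in \cite{BTT}. A variant of the identity gives an estimate of Kipnis--Varadhan type \cite{KV}, from which we derive a mixing property of $W$.

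We then add a perturbation $h\in\HH^s$, which lies outside the Cameron--Martin space $\HH^1$. We write $U=W+z$, where $z$ is soon supported on frequencies above $N$, and where the low-frequency part of the interaction is treated as a shift of the noise driving $W$. By Girsanov's theorem, this shift changes probabilities by a factor of about $\exp(N^{2(1-s)})$. Since $\wick{W^j}$ has the tails of the $j$th power of a Gaussian, it remains of size about $N^{j(1-s)}$. This suffices to control $z$ when $(k-1)(1-s)<1$.

The splitting is in the spirit of Bourgain's high-low method \cite{Bo98}, with the cost of the shift in the role of the energy. Shifting low frequencies of the noise is classical in ergodic theory \cite{EMS,Ha}, and Kulik and Scheutzow \cite{KS} used such generalized couplings to prove well-posedness of delay equations. The closest precedent is \cite{To2}, where a Girsanov shift couples solutions of SDNLW whose data differ by an element of $\HH^{1-\eps}$. What we add is the comparison of the cost with the tails, which makes the coupling succeed with probability close to one.

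Sections \ref{S2} and \ref{S3} contain the deterministic and the probabilistic estimates. The process $W$ is studied in Section \ref{S4}. In Section \ref{S5} we construct the coupling and prove the two theorems.

\section{Deterministic estimates}\label{S2}

\subsection{Spectral bounds and function spaces}
Uniformly in $x\in\M$ and $\Lambda\ge0$, we have
\begin{equation}\label{spec}
\sum_{\lambda_n\in[\Lambda,\Lambda+1)}\varphi_n(x)^2\les\jb\Lambda,\qquad\sum_{\lambda_n\le\Lambda}|\nabla\varphi_n(x)|^2\les\jb\Lambda^4.
\end{equation}
The first bound is H\"ormander's \cite{Ho}. It gives $\s_M(x)\les\log M$, and $\sum_n\jb{\lambda_n}^{-\s}<\infty$ for $\s>2$. The second follows by duality from Agmon's inequality $\|\nabla f\|_{L^\infty}^2\les\|f\|_{H^1}\|f\|_{H^3}$.

We write $\CC^\s=B^\s_{\infty,\infty}(\M)$. Sobolev and Besov spaces on $\M$ can be described in charts (see \cite[Section 2]{ORT}), so the Euclidean embeddings and product rules apply. In particular, $\CC^{1/2}$ is an algebra which acts boundedly by multiplication on $H^\s$ and $\CC^\s$ for $|\s|<\frac12$.

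For real $N\ge1$, let $\Pi_N$ be the orthogonal projection onto the modes $\lambda_n\le N$, and let $\Pi_N^\perp=1-\Pi_N$. From now on we fix $k$ and $s$ as in Theorem \ref{T1}, and $\al,\dl$ such that
\begin{equation}\label{par}
\al=1-s,\qquad0<2\dl\le\al,\qquad(k-1)\al+(k+2)\dl\le1 .
\end{equation}
Note that $\al<\frac12$.

\begin{lemma}\label{L:prod}
For every sufficiently small $\eps>0$, the following estimates hold.

\textup{(i)} For $0\le\ell\le k$,
\[
\|fz_1\cdots z_\ell\|_{H^{\dl-\al}}\les\|f\|_{\CC^{-\eps}}\prod_{i=1}^\ell\|z_i\|_{H^s}.
\]

\textup{(ii)} Let $\beta_\ell=\dl$ for $1\le\ell<k$, and $\beta_k=\al-\dl$. If $\Pi_Nz=0$, then for $1\le\ell\le k$,
\[
N^{\beta_\ell}\|fz^\ell\|_{H^{-\beta_\ell}}\les N^{\ell\al-1+2\dl}\|f\|_{\CC^{-\eps}}\|z\|_{H^s}^\ell .
\]
\end{lemma}

\begin{proof}
Let $a,\beta\in(0,1)$ satisfy $\ell a<1+\beta$. We claim that, for small $\eps$,
\begin{equation}\label{prod}
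\|fz_1\cdots z_\ell\|_{H^{-\beta}}\les\|f\|_{\CC^{-\eps}}\prod_{i=1}^\ell\|z_i\|_{H^{1-a}}.
\end{equation}
Indeed, $H^\beta\subset W^{2\eps,r_0}$ and $H^{1-a}\subset W^{2\eps,r_1}$, with $\frac2{r_0}=1-\beta+2\eps$ and $\frac2{r_1}=a+2\eps$. For small $\eps$, we have $\frac1r:=\frac1{r_0}+\frac\ell{r_1}<1$. The fractional Leibniz rule gives
\[
\|z_0z_1\cdots z_\ell\|_{W^{2\eps,r}}\les\|z_0\|_{H^\beta}\prod_{i=1}^\ell\|z_i\|_{H^{1-a}}.
\]
Since $\CC^{-\eps}\subset W^{-2\eps,r'}$, \eqref{prod} follows by duality.

For (i), take $a=\al$ and $\beta=\al-\dl$. For (ii), take $\beta=\beta_\ell$ and $a=(1+\beta_\ell-2\dl)/\ell$. By \eqref{par} we have $\al\le a<1$, so $\|z\|_{H^{1-a}}\le N^{\al-a}\|z\|_{H^s}$. Finally, $\beta_\ell+\ell(\al-a)=\ell\al-1+2\dl$.
\end{proof}

We fix such an $\eps$, with $\eps<\dl<\frac14$. It suffices to prove the theorems for these values of $\eps$.

\subsection{Local theory}
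Given a continuous function $\gamma\ge0$ on $\R_+$, let
\[
L=\dt^2+\gamma(t)\dt+1-\Dg.
\]
Let $S(t,t')$, $t\ge t'$, be the propagator of $Lv=0$ acting on pairs. It commutes with $\Pi_N$ and is a contraction on each $\HH^\s$. We write $\I(f)(t)=\int_0^tS(t,t')(0,f(t'))\,dt'$.

\begin{lemma}\label{L:loc}
Let $0<T_0\le\infty$, $\vec y\in C([0,T_0);\HH^s)$, and $f_0,\dots,f_k\in L^2_{\rm loc}(\R_+;\CC^{-\eps})$. Let $Q(t)$ be either the identity or $\Pi^\perp_{N(t)}$ for a continuous function $N(t)\ge1$.

\textup{(i)} The equation
\[
\vec v=\vec y-\I\Big(Q\sum_{\ell=0}^kf_\ell v^\ell\Big)
\]
has a unique maximal solution $\vec v\in C([0,T^*);\HH^s)$, where $0<T^*\le T_0$. If $T^*<T_0$, then $\vec v$ is unbounded in $\HH^s$ on $[0,T^*)$.

\textup{(ii)} Let $Q$ be the identity and let $f^M_\ell\to f_\ell$ in $L^2_{\rm loc}(\R_+;\CC^{-\eps})$. Let $v_M$ solve the equation with the nonlinearity $\sum_\ell f_\ell^Mv^\ell$, or with $\bP_M\sum_\ell f_\ell^M(\bP_Mv)^\ell$. Then, for each $T<T^*$, $v_M$ exists on $[0,T]$ for large $M$, and $\vec v_M\to\vec v$ in $C([0,T];\HH^s)$.
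\end{lemma}

\begin{proof}
By Lemma \ref{L:prod}\,(i), each of these nonlinearities is bounded and Lipschitz from any ball of $H^s$ to $H^{s-1}$, with constants bounded in $L^2_{\rm loc}(dt)$ uniformly in $M$. Picard iteration gives (i). Evaluated at the fixed function $v$, the approximate nonlinearities converge to $\sum f_\ell v^\ell$ in $L^1([0,T];H^{s-1})$, because the contractions $\bP_M$ tend strongly to the identity. Gronwall's inequality, applied as long as $\|\vec v_M-\vec v\|_{\HH^s}\le1$, gives (ii).
\end{proof}

The iteration also shows that, for adapted data, the solution is adapted and $T^*$ is a stopping time.

\section{Probabilistic estimates}\label{S3}

\subsection{Wick powers and Gibbs densities}
The generating function $e^{\tau x-\s\tau^2/2}=\sum_j\frac{\tau^j}{j!}H_j(x;\s)$ yields $H_j(cx;c^2\s)=c^jH_j(x;\s)$ and
\begin{align}
H_j(x+y;\s)&=\sum_{\ell=0}^j\binom j\ell H_{j-\ell}(x;\s)y^\ell,\label{H1}\\
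H_j(x;\s-d)&=\sum_{0\le2i\le j}\frac{j!}{i!(j-2i)!}\Big(\frac d2\Big)^iH_{j-2i}(x;\s).\label{H2}
\end{align}
We rely on the following fixed-time estimate, which is established in the proof of \cite[Proposition 3.4]{ORT}.

\begin{proposition}\label{P:ORT}
For each $j\ge1$ there are $C,\kappa>0$ such that, for all $r\ge2$ and all $M$,
\[
\|\wick{q^j}\|_{L^r(\mu;\CC^{-\eps})}+M^\kappa\big\|H_j(\bP_Mq;\s_M(x))-\wick{q^j}\big\|_{L^r(\mu;\CC^{-\eps})}\le Cr^{j/2}.
\]
\end{proposition}

Let $\G$ be the set of $q\in H^{-\eps}$ for which the limit \eqref{wick} exists in $\CC^{-\eps}$ for all $j\le k+1$. Since $M$ is dyadic, $q\in\G$ holds $\mu$-almost surely. If $q\in\G$, $v\in H^s$, and $j\le k$, then \eqref{H1} and Lemma \ref{L:prod} show that the limit \eqref{wick} for $q+v$ exists in $H^{-\al}$, and that
\begin{equation}\label{binom}
\wick{(q+v)^j}=\sum_{\ell=0}^j\binom j\ell\wick{q^{j-\ell}}\,v^\ell .
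\end{equation}
In particular, the right-hand side depends only on the sum $q+v$. This lets us pass freely between different decompositions of the same field.

Let $Y=H^{1/4}(\M)\cap L^{k+1}(\M)$. For $a=(a_0,\dots,a_k)\in Y^{k+1}$, put $\|a\|_Y=\sum_j\|a_j\|_Y$ and
\[
V_M[a](q)=\sum_{j=0}^k\frac1{j+1}\int_\M a_j\,H_{j+1}(\bP_Mq;\s_M(x))\,dx .
\]
As $\CC^{-\eps}\subset H^{-1/4}$, the limit $V[a]=\lim_MV_M[a]$ exists on $\G$.

\begin{lemma}\label{L:Nelson}
Suppose that $\|a\|_Y\le K$ and that $a_k$ is a constant with $a_k\ge K^{-1}$. Then
\begin{equation}\label{lower}
V_M[a](q)\ge c_K\|\bP_Mq\|_{L^{k+1}}^{k+1}-C_K(\log M)^{\frac{k+1}2},
\end{equation}
and $\|e^{-V_M[a]}\|_{L^2(\mu)}+\|e^{-V[a]}\|_{L^2(\mu)}\le C'_K$ for all $M$.
\end{lemma}

\begin{proof}
This is Nelson's argument; see \cite{Si}. We have
\[
H_{k+1}(x;\s)\ge\tfrac12x^{k+1}-C\s^{\frac{k+1}2},\qquad|H_j(x;\s)|\les|x|^j+\s^{j/2}.
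\]
Also, $|b||x|^j\le\eta|x|^{k+1}+C_\eta(1+|b|^{k+1})$ for $j\le k$ and $\eta>0$. This gives \eqref{lower}.

For large $\lambda$, let $M'$ be the largest dyadic integer with $C_K(\log M')^{(k+1)/2}\le\lambda-1$. The event $\{V_M[a]<-\lambda\}$ is empty if $M\le M'$. Otherwise it is contained in $\{|V_M[a]-V_{M'}[a]|>1\}$. By Proposition \ref{P:ORT} and Chebyshev's inequality, its measure is at most
\[
C\exp\big(-c(M')^{\frac{2\kappa}{k+1}}\big)\le C\exp\big(-c'e^{c'\lambda^{2/(k+1)}}\big).
\]
This decays faster than any exponential in $\lambda$, which bounds $e^{-V_M[a]}$ in $L^2(\mu)$. Fatou's lemma gives the bound for $V[a]$.
\end{proof}

\subsection{Estimates on the stochastic convolution}
The vectors
\[
\Gamma_n(t)=\big(\jb{\lambda_n}\jb{\Psi(t),\varphi_n},\jb{\dt\Psi(t),\varphi_n}\big)^{\mathsf T}
\]
are independent centered Gaussian processes. With $e_2=(0,1)^{\mathsf T}$, they solve
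\[
d\Gamma_n=J_n\Gamma_ndt+\sqrt{1+\nu}\,e_2\,dB_n,\qquad J_n=\begin{pmatrix}0&\jb{\lambda_n}\\-\jb{\lambda_n}&-\nu\end{pmatrix}.
\]
Setting $\varpi_n=(\jb{\lambda_n}^2-\nu^2/4)^{1/2}$, we have
\begin{equation}\label{expJ}
e^{tJ_n}=e^{-\nu t/2}\Big(\cos(\varpi_nt)\,\mathrm{Id}+\frac{\sin(\varpi_nt)}{\varpi_n}\big(J_n+\tfrac\nu2\mathrm{Id}\big)\Big).
\end{equation}

\begin{lemma}\label{L:cov}
The covariance matrix $C_n(t)$ of $\Gamma_n(t)$ is invertible for $t>0$. Locally uniformly in $t$, and uniformly if $\nu=1$, it satisfies
\[
C_n(t)=\theta(t)\,\mathrm{Id}+O(\jb{\lambda_n}^{-1}).
\]
Moreover, $\s_M(t,x)=\theta(t)\s_M(x)-\theta'(t)\ee_M(t,x)$, where
\begin{equation}\label{eM}
\ee_M(t,x)=\sum_n\psi_0\Big(\frac{\lambda_n^2}{M^2}\Big)^2\frac{\varphi_n(x)^2}{\jb{\lambda_n}^2}\bigg[\frac{\sin(2\varpi_nt)}{2\varpi_n}+\nu\frac{\sin^2(\varpi_nt)}{2\varpi_n^2}\bigg].
\end{equation}
\end{lemma}

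\begin{proof}
By \eqref{expJ}, $e^{tJ_n}e_2=e^{-\nu t/2}b_n(t)$, with
\[
b_n(t)=\Big(\frac{\jb{\lambda_n}}{\varpi_n}\sin(\varpi_nt),\ \cos(\varpi_nt)-\frac\nu{2\varpi_n}\sin(\varpi_nt)\Big)^{\mathsf T}.
\]
It\^o's isometry gives
\[
C_n(t)=\theta_0e^{tJ_n}e^{tJ_n^{\mathsf T}}+(1+\nu)\int_0^te^{-\nu t'}b_nb_n^{\mathsf T}dt'.
\]
The integral is positive definite, since the two components of $b_n$ are linearly independent functions. Using $J_n+J_n^{\mathsf T}=-2\nu e_2e_2^{\mathsf T}$, we find
\[
C_n'=(1+\nu-2\nu\theta_0)e^{-\nu t}b_nb_n^{\mathsf T}=2\theta'b_nb_n^{\mathsf T}.
\]
Up to $O(\jb{\lambda_n}^{-1})$, the entries of $2b_nb_n^{\mathsf T}-\mathrm{Id}$ are $\pm\cos(2\varpi_nt)$ and $\sin(2\varpi_nt)$. An integration by parts gives the asymptotics of $C_n$. Finally, the upper left entry of $C_n$ equals $\theta-\theta'[\cdots]$, with the bracket of \eqref{eM}. Indeed, both equal $\theta_0$ at $t=0$ and, as $\theta''=-\nu\theta'$, both have derivative $2\theta'\jb{\lambda_n}^2\varpi_n^{-2}\sin^2(\varpi_nt)$.
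\end{proof}

\begin{lemma}\label{L:Psi}
Almost surely, $\vec\Psi\in C(\R_+;\HH^{-\eps})$, and $H_j(\bP_M\Psi;\s_M(t,x))$ converges to a limit $\Psi^{\diamond j}$, both in $L^2_{\rm loc}(\R_+;\CC^{-\eps})$ and in $\CC^{-\eps}$ for almost every $t$.
\end{lemma}

\begin{proof}
Doob's inequality for $e^{-tJ_n}\Gamma_n(t)$ gives $\E\sup_{t\le T}|\Gamma_n(t)|^2\le C_T$. The first claim follows, since $\sum_n\jb{\lambda_n}^{-2-2\eps}<\infty$.

For fixed $t\le T$, we can add to $\Psi(t)$ an independent Gaussian field so as to obtain $C_T^{1/2}q$, where $q$ is distributed as under $\mu$. The generating function shows that
\[
H_j(\bP_M\Psi(t);\s_M(t,x))=C_T^{j/2}\,\E\big[H_j(\bP_Mq;\s_M(x))\,\big|\,\Psi(t)\big].
\]
By Jensen's inequality and Proposition \ref{P:ORT}, the increment from $M$ to $2M$ is $O(M^{-\kappa})$ in $L^2(\Omega;\CC^{-\eps})$, uniformly in $t\le T$. We conclude by summing over dyadic $M$.
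\end{proof}

The correction $\ee_M$ will enter the coefficients of \eqref{Lan0}. We therefore need to control its variation in time.

\begin{lemma}\label{L:e}
The functions $\ee_M$ converge in $C_b(\R_+;\CC^{1/2})$ to a limit $\ee$, and
\[
\sup_{T\ge0}\|\dt\ee\|_{L^2([T,T+1];Y)}<\infty .
\]
\end{lemma}

\begin{proof}
For dyadic $\Lambda\ge1$, let $\ee^\Lambda$ be the sum \eqref{eM} without the cutoff, restricted to $\Lambda\le\jb{\lambda_n}<2\Lambda$. By \eqref{spec} and the Cauchy--Schwarz inequality,
\[
\Lambda|\ee^\Lambda|+|\nabla\ee^\Lambda|+|\dt\ee^\Lambda|+\Lambda^{-1}|\nabla\dt\ee^\Lambda|\les1 .
\]
Hence $\|\ee^\Lambda(t)\|_{\CC^{1/2}}\les\Lambda^{-1/2}$. The same holds with the cutoff inserted, which proves the convergence.

For any finitely supported sequence $(c_n)$, we have
\[
\int_T^{T+1}\Big|\sum_nc_ne^{\pm2i\varpi_nt}\Big|^2dt\les\sum_{m\ge0}\Big(\sum_{\lambda_n\in[m,m+1)}|c_n|\Big)^2 .
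\]
To see this, majorize $\mathbf 1_{[0,1]}$ by a Schwartz function with compactly supported Fourier transform, translate it by $T$, and expand the square. For fixed $x$, the function $\dt\ee^\Lambda$ consists of two such sums, with $|c_n|\les\Lambda^{-2}\varphi_n(x)^2$. Thus \eqref{spec} gives $\|\dt\ee^\Lambda(\cdot,x)\|_{L^2([T,T+1])}\les\Lambda^{-1/2}$. Interpolating with the pointwise bounds, we obtain on $[T,T+1]\times\M$
\[
\|\dt\ee^\Lambda\|_{L^2_tH^{1/4}_x}\les\Lambda^{-\frac38+\frac14},\qquad\|\dt\ee^\Lambda\|_{L^{k+1}_{t,x}}\les\Lambda^{-\frac1{k+1}}.
\]
Both bounds are summable in $\Lambda$.
\end{proof}

\section{Langevin dynamics with time-dependent coefficients}\label{S4}

We now consider the equation
\begin{equation}\label{Lan}
LU+F_t(U)=\sqrt{2\gamma(t)}\,\xi,\qquad F_t(q)=\sum_{j=0}^ka_j(t)\,\wick{q^j},
\end{equation}
under the following assumptions.
\begin{itemize}
\item[(A1)] $\gamma$ is continuous and positive, $\gamma(t)\to1$ as $t\to\infty$, and $\gamma-1\in L^1(\R_+)$.
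\item[(A2)] Each $a_j$ belongs to $C(\R_+;\CC^{1/2})$ and has a limit $a_j(\infty)$ in $\CC^{1/2}$, and $\dt a_j\in L^1(\R_+;Y)$. The coefficient $a_k$ does not depend on $x$, and $\inf_ta_k(t)>0$.
\end{itemize}
By \eqref{expJ} with $\nu=1$, assumption (A1), and Gronwall's inequality,
\begin{equation}\label{decay}
\|S(t,t')\|_{\HH^\s\to\HH^\s}\les e^{-(t-t')/2},\qquad t\ge t'\ge0 .
\end{equation}

Let $Z$ solve $LZ=\sqrt{2\gamma}\,\xi$ with $\vec Z(0)=X$. The covariance of each normalized mode of $\vec Z$ solves $C'=JC+CJ^{\mathsf T}+2\gamma e_2e_2^{\mathsf T}$, where $J$ is the matrix $J_n$ with $\gamma(t)$ in place of $\nu$. The identity matrix is a solution, so $\vec Z(t)$ has law $\mu$ for every $t$. As in Lemma \ref{L:Psi}, almost surely $\vec Z\in C(\R_+;\HH^{-\eps})$, $Z(t)\in\G$ for almost every $t$, and the limits $\wick{Z^j}$ exist in $L^2_{\rm loc}(\R_+;\CC^{-\eps})$.

For $q\in\G$ and $v\in H^s$, \eqref{binom} gives
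\begin{equation}\label{expand}
F_t(q+v)=\sum_{\ell=0}^kf_\ell(t,q)v^\ell,\qquad f_\ell(t,q)=\sum_{j=\ell}^k\binom j\ell a_j(t)\,\wick{q^{j-\ell}}.
\end{equation}
Hence, for $\vec U(0)=X+h$ with $h\in\HH^s$, Lemma \ref{L:loc} provides a unique maximal solution $U=Z+v$ of \eqref{Lan}.

We denote by $W$ the solution with $h=0$. We introduce the probability measures
\begin{equation}\label{hatP}
d\wh\PP\propto e^{-V[a(0)](X)}d\PP,\qquad d\rho_\infty\propto e^{-V[a(\infty)]}d\mu,
\end{equation}
where $V$ is evaluated at the first component. The measure $\wh\PP$ is equivalent to $\PP$, and $B$ remains a Wiener process under it. Let $\TT$ be the set of smooth functions of finitely many coordinates $q_n,p_n$ which are bounded together with all their derivatives.

\begin{proposition}\label{P:ref}
Almost surely, $W$ is global. There exist $r\in(2,\infty)$ and $C>0$, which do not depend on the underlying probability space, such that
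\begin{equation}\label{dens}
\sup_{t\ge0}\wh\E\,|G(\vec W(t))|\le C\|G\|_{L^r(\mu)}
\end{equation}
for all Borel functions $G$, and
\begin{equation}\label{KV}
\wh\E\bigg|\int_0^\infty\chi(t)\big[(\partial_{p_n}-p_n)\zeta\big](\vec W(t))\,dt\bigg|\le C\|\chi\|_{L^2}\|\zeta\|_{L^\infty}
\end{equation}
for all $n\ge0$, $\zeta\in\TT$, and $\chi\in C_c(\R_+)$.
\end{proposition}

\subsection{The frequency truncated dynamics}
Let $W_M$ solve
\begin{equation}\label{WM}
LW_M+\bP_M\sum_{j=0}^ka_j(t)H_j(\bP_MW_M;\s_M(x))=\sqrt{2\gamma}\,\xi,\qquad\vec W_M(0)=X .
\end{equation}
Its high modes $\lambda_n>M$ are those of $Z$, and they are independent of the low modes $\lambda_n\le M$. We write $\E_M[\,\cdot\,]=\E[e^{-V_M[a(0)](X)}\,\cdot\,]$ and define the work
\[
\A(t)=\int_0^tV_M[\dt a(t')](W_M(t'))\,dt'.
\]
Let $n$ be a low mode. Let $\psi=\chi(t)\zeta(q,p)$, where $\chi\in C_c(\R_+)$ and $\zeta\in\TT$ depends only on the low modes. Evaluating along $\vec W_M$, we set
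\[
\K(t)=\int_0^t(\partial_{p_n}-p_n)\psi\,dt'+\int_0^t\frac{\psi}{\sqrt{2\gamma}}\,dB_n-\int_0^t\frac{\psi^2}{4\gamma}\,dt'.
\]
For $\psi=0$, the next lemma is the half of Jarzynski's identity that we need.

\begin{lemma}\label{L:Jar}
Almost surely, $W_M$ is global. For all $t\ge0$ and all Borel $G\ge0$,
\begin{equation}\label{Jar}
\E_M\big[G(\vec W_M(t))\,e^{\K(t)-\A(t)}\big]\le\int G\,e^{-V_M[a(t)]}d\mu .
\end{equation}
\end{lemma}

\begin{proof}
After integrating out the high modes, we may assume that $G$ depends only on the low modes $\mathbf x=(q,p)\in\R^{2d}$. Put
\[
\mathcal E_t(\mathbf x)=\frac12\sum_{\lambda_m\le M}\big(\jb{\lambda_m}^2q_m^2+p_m^2\big)+V_M[a(t)](q).
\]
With $\mathbf e_n$ the $n$th basis vector of $\R^d$, consider the two systems
\begin{equation}\label{pm}
dq=p\,dt,\qquad dp=\big(-\nabla_q\mathcal E_t\pm\gamma p+\psi\,\mathbf e_n\big)dt+\sqrt{2\gamma}\,dB .
\end{equation}
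The low modes of $\vec W_M$ solve \eqref{pm} with the minus sign and $\psi=0$. It\^o's formula gives
\begin{equation}\label{Ito}
d\,\mathcal E_t(\mathbf x_t)=\big(V_M[\dt a]\pm\gamma|p|^2+\psi p_n+\gamma d\big)dt+\sqrt{2\gamma}\,p\cdot dB .
\end{equation}
By \eqref{lower}, for $C_M$ large the function $\mathcal E_t+C_M$ is positive and coercive, and the drift in \eqref{Ito} is at most $C_{M,\psi}(1+\|\dt a\|_Y)(\mathcal E_t+C_M)$. Hence none of these systems explodes.

Take the \emph{plus} sign and fix the Brownian path. Subtracting $\int\sqrt{2\gamma}\,dB$ from $p$ turns \eqref{pm} into an ordinary differential equation. Therefore $\mathbf x_0\mapsto\mathbf x_t$ is injective and $C^1$ on the open set where it is defined, with Jacobian
\[
\mathcal J_t=\exp\int_0^t(\gamma d+\partial_{p_n}\psi)\,dt'.
\]
We change variables and take the expectation. This yields
\[
\int_{\R^{2d}}\E\big[G(\mathbf x_t)e^{-\mathcal E_t(\mathbf x_t)}\mathcal J_t\big]d\mathbf x_0\le\int_{\R^{2d}}Ge^{-\mathcal E_t}d\mathbf x .
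\]
By \eqref{Ito}, $e^{-\mathcal E_t(\mathbf x_t)}\mathcal J_t$ equals
\[
e^{-\mathcal E_0(\mathbf x_0)}\exp\Big(\int_0^t\big((\partial_{p_n}-p_n)\psi-V_M[\dt a]\big)dt'\Big)\exp\Big(-\int_0^t\sqrt{2\gamma}\,p\cdot dB-\int_0^t\gamma|p|^2dt'\Big).
\]
The last factor is the Girsanov density which adds $-2\gamma p$ to the drift, and so turns the plus sign in \eqref{pm} into the minus sign. Girsanov's theorem applies by localization, since neither system explodes. A second application removes the bounded drift $\psi\,\mathbf e_n$ and produces the last two terms of $\K$. Dividing by the normalizing constant of the Gaussian measure, we obtain \eqref{Jar}.
\end{proof}

We next remove the weight $e^{-\A}$.

\begin{lemma}\label{L:work}
There is $\eta_*\in(0,1]$ such that $\sup_M\sup_{t\ge0}\E_M[e^{\eta_*\A(t)}]<\infty$.
\end{lemma}

\begin{proof}
Let $\Lambda(t)=C_0\|\dt a(t)\|_Y$, which belongs to $L^1(\R_+)$, and write $\dt a=\Lambda b$ with $\|b(t)\|_Y\le C_0^{-1}$. If $C_0$ is large, then $a(t)-b(t)$ satisfies the hypotheses of Lemma \ref{L:Nelson} uniformly in $t$. By \eqref{Jar} with $\psi=0$,
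\begin{equation}\label{w1}
\E_M\big[e^{V_M[b(t)](W_M(t))-\A(t)}\big]\le\int e^{-V_M[a(t)-b(t)]}d\mu\le C .
\end{equation}
Let $\eta$ solve $\eta'=-\Lambda\eta(1+\eta)$ with $\eta(0)=1$. Then $\frac\eta{1+\eta}=\frac12\exp(-\int_0^t\Lambda)$, so $\eta$ decreases to a limit $\eta_*>0$. Using $x\le e^x$, we get, for almost every $t$,
\[
\frac d{dt}e^{\eta\A}=\Lambda\eta\big(V_M[b](W_M)-(1+\eta)\A\big)e^{\eta\A}\le\Lambda\,e^{V_M[b](W_M)-\A}.
\]
Integrating and using \eqref{w1}, we find $\E_M[e^{\eta(t)\A(t)}]\le\E_M[1]+C\|\Lambda\|_{L^1}$. It remains to note that $e^{\eta_*\A}\le1+e^{\eta\A}$ and $\E_M[1]\le C$.
\end{proof}

\subsection{Proof of Proposition \ref{P:ref}}
Let $r_0=1+\eta_*^{-1}$ and $r=2r_0$. By H\"older's inequality and Lemmas \ref{L:Jar}, \ref{L:work}, and \ref{L:Nelson},
\begin{equation}\label{densM}
\E_M|G(\vec W_M(t))|\le\E_M\big[|G(\vec W_M(t))|^{r_0}e^{-\A(t)}\big]^{\frac1{r_0}}\,\E_M\big[e^{\eta_*\A(t)}\big]^{1-\frac1{r_0}}\le C\|G\|_{L^r(\mu)}.
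\end{equation}
We apply this with $G=\|H_j(\bP_Mq;\s_M(x))\|_{\CC^{-\eps}}$. By Proposition \ref{P:ORT} and Duhamel's formula for \eqref{WM},
\[
\E_M\|\vec W_M-\vec Z\|_{C([0,T];\HH^s)}\le CT .
\]
The weights $e^{-V_M[a(0)](X)}$ converge almost surely to a positive limit. Fatou's lemma thus shows that $\liminf_M\|\vec W_M-\vec Z\|_{C([0,T];\HH^s)}$ is almost surely finite. By Lemma \ref{L:loc}\,(ii), this quantity bounds $\|\vec W(t)-\vec Z(t)\|_{\HH^s}$ at all times $t\le T$ at which $W$ exists. Therefore $W$ is global, and $\vec W_M-\vec W\to0$ in $C([0,T];\HH^s)$ for every $T$.

Fatou's lemma and \eqref{densM} now give \eqref{dens} for bounded continuous $G$. Consequently, the law of $\vec W(t)$ under $\wh\PP$ has a density of norm at most $C$ in $L^{r'}(\mu)$, and \eqref{dens} holds for all $G$.

To prove \eqref{KV}, assume that $\|\chi\|_{L^2}\|\zeta\|_{L^\infty}\le1$. Take $M$ large and $T$ beyond the support of $\chi$. Denote by $I_1$ and $I_2$ the first two terms of $\K(T)$. The third term is bounded, so
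\[
\max(I_1,0)\le e^{\K(T)-\A(T)}+\eta_*^{-1}e^{\eta_*\A(T)}+|I_2|+C .
\]
The $\E_M$-expectation of the right-hand side is bounded, by \eqref{Jar} with $G=1$, Lemmas \ref{L:Nelson} and \ref{L:work}, and It\^o's isometry. Replacing $\psi$ by $-\psi$, we get $\E_M|I_1|\le C$. Fatou's lemma gives \eqref{KV}. \qed

\begin{corollary}\label{C:tail}
Almost surely, $W(t)\in\G$ for almost every $t$, and
\begin{equation}\label{log}
\sup_{t\ge0}\,(\log(2+t))^{-k/2}\|\I(F(W))(t)\|_{\HH^s}<\infty .
\end{equation}
Moreover, for $1\le j\le k$ and $R\ge1$,
\begin{equation}\label{tail}
\wh\PP\Big(\big\|\jb t^{-1}\wick{W^j}\big\|_{L^2(\R_+;\CC^{-\eps})}>R^j\Big)\le Ce^{-cR^2}.
\end{equation}
\end{corollary}

\begin{proof}
The first claim follows from \eqref{dens} and Fubini's theorem. By \eqref{dens} and Proposition~\ref{P:ORT}, $\|\wick{W(t)^j}\|_{L^m(\wh\PP;\CC^{-\eps})}\les m^{j/2}$, uniformly in $t\ge0$ and $m\ge2$. Minkowski's and Chebyshev's inequalities give \eqref{tail}. In the same way,
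\[
\wh\PP\big(\|F(W)\|_{L^1([i,i+1];H^{-\al})}>R^k\big)\le Ce^{-cR^2}
\]
for all integers $i\ge0$. The Borel--Cantelli lemma and \eqref{decay} then give \eqref{log}.
\end{proof}

\subsection{Mixing}
The next statement is stable under absolutely continuous changes of the probability measure, which is what the coupling argument requires.

\begin{proposition}\label{P:mix}
For every $\Theta\in L^1(\wh\PP)$ and every bounded Borel function $G$,
\[
\lim_{t\to\infty}\wh\E\big[\Theta\,G(\vec W(t))\big]=\wh\E[\Theta]\int G\,d\rho_\infty .
\]
\end{proposition}

\begin{proof}
By conditioning, density, and linearity, we may assume that $\Theta$ is nonnegative, bounded, of mean one, and $\F_{T_0}$-measurable for some $T_0<\infty$. By \eqref{dens},
\[
\pi_t(G):=\wh\E\big[\Theta\,G(\vec W(t))\big]=\int Gf_t\,d\mu,
\]
where the probability densities $f_t$ are bounded in $L^{r'}(\mu)$. It suffices to show that every weak limit point $f$ of $f_t$, as $t\to\infty$, equals $d\rho_\infty/d\mu$.

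For $t\in[0,\infty]$, set
\[
\LL_t=\sum_n\Big[p_n\partial_{q_n}-\big(\jb{\lambda_n}^2q_n+\jb{F_t(q),\varphi_n}\big)\partial_{p_n}+\gamma(t)(\partial_{p_n}-p_n)\partial_{p_n}\Big].
\]
Let $G=\zeta$ or $G=p_n\zeta$, with $\zeta\in\TT$. It\^o's formula gives $\frac d{dt}\pi_t(G)=\pi_t(\LL_tG)$ for almost every $t>T_0$. Here $\LL_tG$ is bounded in $L^r(\mu)$ and converges there to $\LL_\infty G$. In particular, $t\mapsto\pi_t(\zeta)$ is Lipschitz on $[T_0,\infty)$. Since $\TT$ is dense in $L^r(\mu)$, the map $t\mapsto\pi_t(G)$ is uniformly continuous on $[T_0,\infty)$ for every $G\in L^r(\mu)$.

By \eqref{KV} and duality, $t\mapsto\pi_t((\partial_{p_n}-p_n)\zeta)$ belongs to $L^2(\R_+)$. Being uniformly continuous for $t\ge T_0$, it satisfies
\begin{equation}\label{stein}
\lim_{t\to\infty}\pi_t\big((\partial_{p_n}-p_n)\zeta\big)=0 .
\end{equation}
Hence $\int f\,(\partial_{p_n}-p_n)\zeta\,d\mu=0$ for all $n$ and $\zeta$. Thus the conditional expectation of $f$ given finitely many coordinates has vanishing weak derivatives in the variables $p_n$. By martingale convergence, $f$ depends only on $q$.

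Now let $\zeta\in\TT$ depend only on $q$. Then \eqref{stein} says that $\pi_t(p_n\zeta)\to0$. Therefore $\int_t^{t+\tau}\pi_{t'}(\LL_\infty(p_n\zeta))\,dt'\to0$ for each $\tau>0$, and uniform continuity gives $\pi_t(\LL_\infty(p_n\zeta))\to0$. Passing to the limit and integrating in $p$, we obtain
\begin{equation}\label{ibp}
\int\Big[\partial_{q_n}\zeta-\big(\jb{\lambda_n}^2q_n+\jb{F_\infty(q),\varphi_n}\big)\zeta\Big]f\,d\mu=0 .
\end{equation}

Fix $n$ and write $V=V[a(\infty)]$. For almost every value of $(q_m)_{m\ne n}$, the functions $V_M[a(\infty)]$ are polynomials in $q_n$, of degree at most $k+1$, which converge for almost every $q_n$. Their coefficients then converge. So $V$ is a polynomial in $q_n$, with derivative $\jb{F_\infty(q),\varphi_n}$.

In \eqref{ibp}, take $\zeta=\zeta_1(q_n)\zeta_2$, where $\zeta_2\in\TT$ is a function of $(q_m)_{m\ne n}$ and $\zeta_1$ ranges over a countable dense subset of $C_c^\infty(\R)$. We find that $\partial_{q_n}f=-f\partial_{q_n}V$ in the sense of distributions on almost every line in the direction $q_n$. Hence $fe^V$ agrees almost everywhere with a function that does not depend on $q_n$. This holds for every $n$, so $fe^V$ is constant by Kolmogorov's zero-one law. Since $\int f\,d\mu=1$, the proof is complete.
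\end{proof}

\section{Global well-posedness and convergence to the Gibbs measure}\label{S5}

\subsection{A high-low coupling}
We now pass from $W$ to general data.

\begin{proposition}\label{P:main}
Assume \textup{(A1)} and \textup{(A2)}, and let $h$ be an $\F_0$-measurable element of $\HH^s$. Then the solution $U=Z+v$ of \eqref{Lan} with $\vec U(0)=X+h$ is almost surely global, and $\sup_{t\ge0}\,(\log(2+t))^{-k/2}\|\vec v(t)\|_{\HH^s}<\infty$ almost surely. As $t\to\infty$, the law of $\vec U(t)$ under $\PP$ converges weakly on $\HH^{-\eps}$ to $\rho_\infty$.
\end{proposition}

\begin{proof}
Let $T^*>0$ be the lifespan of $v$, and fix $\eta>0$. Choose $t_1\in(0,1]$ and $K\ge1$ so that the event
\[
E=\Big\{T^*>t_1,\quad\|\vec v\|_{C([0,t_1];\HH^s)}+\sum_{j=1}^k\|\wick{Z^j}\|_{L^2([0,t_1];\CC^{-\eps})}\le K\Big\}
\]
satisfies $\wh\PP(E)\ge1-\eta$. Let $N$ be large and put $N(t)=Ne^{t/2}$. In this proof, constants may depend on $t_1$ and $K$, but not on $N$.

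\smallskip\noindent
\emph{Step 1: the decomposition.}
Let $\chi$ be a smooth function equal to $1$ near $0$ and to $0$ on $[t_1,\infty)$. With $\vec y(t)=S(t,0)h$, set
\[
z_0=\Pi_N^\perp y+\chi\,\Pi_Ny .
\]
Then $\vec z_0(0)=h$ and $Lz_0=(\chi''+\gamma\chi')\Pi_Ny+2\chi'\Pi_N\dt y$. By \eqref{decay}, there is a constant $K_1$ such that, on $E$,
\begin{equation}\label{z0}
\|\vec z_0(t)\|_{\HH^s}\le K_1e^{-t/2},\qquad\|Lz_0\|_{L^2(\R_+;L^2)}\le K_1N^\al .
\end{equation}
Define $z$ by
\begin{equation}\label{zeq}
\vec z=\vec z_0-\I\big(\Pi^\perp_{N(\cdot)}D\big),\qquad D(t)=F_t(U)-F_t(U-z).
\end{equation}
Written for the unknown $v-z$, this equation is of the form treated in Lemma \ref{L:loc}, with $T_0=T^*$. It has an adapted maximal solution on an interval $[0,T_z)$, where $T_z\le T^*$. On this interval, the field $U-z$ has initial datum $X$ and satisfies
\begin{equation}\label{shift}
L(U-z)+F_t(U-z)=\sqrt{2\gamma}\,\xi+g,\qquad g=-\Pi_{N(t)}D-Lz_0 .
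\end{equation}

\smallskip\noindent
\emph{Step 2: the change of measure.}
Introduce the stopping time
\[
\tau=T_z\wedge\inf\Big\{t<T_z:\int_0^t\|g\|_{L^2}^2dt'\ge N^{2\al+\dl}\Big\}.
\]
Set $\wt g=\mathbf 1_{t<\tau}\,g$, so that $\|\wt g\|_{L^2(\R_+;L^2)}^2\le N^{2\al+\dl}$, and
\[
\mathcal R=\exp\Big(-\int_0^\infty\frac{\jb{\wt g,dB}}{\sqrt{2\gamma}}-\int_0^\infty\frac{\|\wt g\|_{L^2}^2}{4\gamma}dt\Big).
\]
The probability measure $d\QQ=\mathcal R\,d\PP$ is equivalent to $\PP$ and agrees with it on $\F_0$. Under $\QQ$, the process $\wt B=B+\int_0^\cdot(2\gamma)^{-1/2}\wt g\,dt$ is a cylindrical Wiener process.

Let $\wt W$ be the global solution of \eqref{Lan} driven by $\wt B$, with initial datum $X$. The results of Section \ref{S4} apply to $\wt W$, with $\wh\PP$ replaced by $d\wh\QQ=\mathcal R\,d\wh\PP$. The linear solution driven by $\wt B$ is $\vec Z+\I(\wt g)$, and $\I(\wt g)\in C(\R_+;\HH^1)$. In view of \eqref{binom}, the function $w=\wt W-Z$ therefore satisfies
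\begin{equation}\label{weq}
\vec w=\I\big(\wt g-F(Z+w)\big),\qquad\vec w\in C(\R_+;\HH^s).
\end{equation}
By \eqref{shift}, $v-z$ solves the same equation on $[0,\tau)$. Uniqueness gives
\begin{equation}\label{ident}
U=\wt W+z\qquad\text{on }[0,\tau).
\end{equation}

Consider the event
\[
E_N=\Big\{\big\|\jb t^{-1}\wick{\wt W^j}\big\|_{L^2(\R_+;\CC^{-\eps})}\le N^{j(\al+\dl)}\ \text{ for }1\le j\le k\Big\}.
\]
The bound on $\wt g$ gives $\wh\E[\mathcal R^{-1}]\le\exp(CN^{2\al+\dl})$. By the Cauchy--Schwarz inequality and \eqref{tail},
\begin{equation}\label{EN}
\wh\PP(E_N^c)^2\le\wh\E[\mathcal R^{-1}]\;\wh\QQ(E_N^c)\le C\exp\big(CN^{2\al+\dl}-cN^{2\al+2\dl}\big).
\end{equation}
Hence $\wh\PP(E\cap E_N)\ge1-2\eta$ for large $N$.

\smallskip\noindent
\emph{Step 3: the bootstrap.}
We work on $E\cap E_N$. Suppose that, for some $T<\tau$,
\begin{equation}\label{boot}
\|\vec z(t)\|_{\HH^s}\le(K_1+1)e^{-t/2},\qquad0\le t\le T .
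\end{equation}
We use the time-dependent norm
\[
\|f\|_{(t)}=\|\Pi_{N(t)}f\|_{L^2}+N(t)^\al\|\Pi_{N(t)}^\perp f\|_{H^{-\al}},
\]
which satisfies $\|f\|_{(t)}\les N(t)^\beta\|f\|_{H^{-\beta}}$ for $0\le\beta\le\al$. We claim that, for almost every $t\le T$,
\begin{equation}\label{key}
\|D(t)\|_{(t)}\le N(t)^{\al-\dl}e^{-t/2}\jb t\,\Xi(t),\qquad\text{where }\|\Xi\|_{L^2([0,T])}\le C,
\end{equation}
with $C$ independent of $T$ and $N$.

For $t\le t_1$, we have $D=F_t(Z+v)-F_t(Z+v-z)$, where $v$ and $z$ are bounded in $H^s$. By \eqref{expand} and Lemma \ref{L:prod}\,(i),
\[
\|D(t)\|_{H^{\dl-\al}}\les1+\sum_{j=1}^k\|\wick{Z(t)^j}\|_{\CC^{-\eps}}.
\]
The definition of $E$ gives \eqref{key} in this range.

For $t>t_1$, we have $\Pi_Nz(t)=0$, by \eqref{zeq} and the choice of $\chi$. By \eqref{ident} and \eqref{expand}, $D=\sum_{\ell=1}^kf_\ell(t,\wt W)z^\ell$. Since $\beta_\ell\le\al-\dl$, Lemma \ref{L:prod}\,(ii) and \eqref{boot} give
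\[
\|D(t)\|_{(t)}\les\Big(\frac{N(t)}N\Big)^{\al-\dl}e^{-t/2}\sum_{\ell=1}^kN^{\ell\al-1+2\dl}\|f_\ell(t,\wt W(t))\|_{\CC^{-\eps}} .
\]
On $E_N$, we have $\|\jb t^{-1}f_\ell(t,\wt W)\|_{L^2(\R_+;\CC^{-\eps})}\les N^{(k-\ell)(\al+\dl)}$. Finally, \eqref{par} shows that, for $\ell\ge1$,
\[
\ell\al-1+2\dl+(k-\ell)(\al+\dl)\le k\al-1+(k+1)\dl\le\al-\dl .
\]
This proves \eqref{key}.

We insert \eqref{key} into \eqref{zeq} and \eqref{shift}. With \eqref{decay} and \eqref{z0}, we get, for $t\le T$,
\begin{align*}
e^{t/2}\|\vec z(t)\|_{\HH^s}&\le K_1+C\int_0^TN(t')^{-\dl}\jb{t'}\,\Xi(t')\,dt'\le K_1+CN^{-\dl},\\
\|g\|_{L^2([0,T];L^2)}&\le K_1N^\al+N^{\al-\dl}\big\|e^{(\al-\dl-1)t/2}\jb t\,\Xi\big\|_{L^2([0,T])}\le CN^\al .
\end{align*}
Take $N$ so large that $CN^{-\dl}\le\frac12$ and $C^2N^{2\al}\le\frac12N^{2\al+\dl}$. By continuity, \eqref{boot} then holds for every $T<\tau$, and the bound on $g$ forces $\tau=T_z$.

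Suppose that $T_z<\infty$. By \eqref{weq}, \eqref{ident}, and \eqref{boot}, both $\vec v-\vec z=\vec w$ and $\vec v$ are bounded in $\HH^s$ on $[0,T_z)$. Lemma \ref{L:loc}, applied to $v$, gives $T_z<T^*$. Applied to $v-z$, it then gives a contradiction. We conclude that, on $E\cap E_N$,
\begin{equation}\label{concl}
T^*=\infty,\qquad U=\wt W+z,\qquad\|\vec z(t)\|_{\HH^s}\le(K_1+1)e^{-t/2}\quad\text{for all }t\ge0 .
\end{equation}

\smallskip\noindent
\emph{Step 4: conclusion.}
On $E\cap E_N$, we have $\vec v=\vec z+\I(\wt g)-\I(F(\wt W))$. The first two terms are bounded in $\HH^s$, and the third obeys \eqref{log}. Since $\eta$ is arbitrary and $\wh\PP$ is equivalent to $\PP$, global existence and the logarithmic bound hold almost surely.

Let $G$ be bounded and Lipschitz on $\HH^{-\eps}$. Proposition \ref{P:mix}, applied to $\wt W$ with $\Theta=d\PP/d\wh\QQ$, gives $\E[G(\wt W(t),\dt\wt W(t))]\to\int G\,d\rho_\infty$. By \eqref{concl},
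\[
\limsup_{t\to\infty}\Big|\E\big[G(\vec U(t))\big]-\int G\,d\rho_\infty\Big|\le2\|G\|_{L^\infty}\,\PP\big((E\cap E_N)^c\big).
\]
The right-hand side tends to $0$ with $\eta$, because $\PP\ll\wh\PP$.
\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
By Lemmas \ref{L:Psi} and \ref{L:loc}, equation \eqref{veq} has a unique maximal solution $v$, whose lifespan $T_v$ is an almost surely positive stopping time. Let $u=\Psi+v$ and fix $t_0>0$. For $t\ge t_0$ we have $\theta(t)>0$, and we set
\[
U=\theta^{-1/2}u,\qquad\gamma=\nu+\frac{\theta'}\theta=\frac{1+\nu}{2\theta},\qquad m=\theta^{-1/2}(\dt^2+\nu\dt)\theta^{1/2}.
\]
With $L$ defined by this $\gamma$, a direct computation gives, for any $f$,
\begin{equation}\label{conj}
\theta^{-1/2}(\dt^2+\nu\dt+1-\Dg)(\theta^{1/2}f)=Lf+mf,\qquad\theta^{-1/2}\sqrt{1+\nu}=\sqrt{2\gamma}.
\end{equation}
We check that $U$ falls under Proposition \ref{P:main}, with the origin of time moved to $t_0$.

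\smallskip\noindent
\emph{The data.}
Define $X'=(q,p)$ by $(\jb{\lambda_n}q_n,p_n)^{\mathsf T}=C_n(t_0)^{-1/2}\Gamma_n(t_0)$. Then $X'$ is $\F_{t_0}$-measurable and has law $\mu$. By Lemma \ref{L:cov},
\[
\E\big\|\theta(t_0)^{-1/2}\vec\Psi(t_0)-X'\big\|_{\HH^s}^2\les\sum_n\jb{\lambda_n}^{2s-4}<\infty .
\]
Let $Z$ solve $LZ=\sqrt{2\gamma}\,\xi$ for $t\ge t_0$, with $\vec Z(t_0)=X'$, and put $y=\theta^{-1/2}\Psi-Z$. The pair $\vec y(t_0)$ differs from $\theta(t_0)^{-1/2}\vec\Psi(t_0)-X'$ by a multiple of $(0,\Psi(t_0))$, which lies in $\HH^s$. By \eqref{conj}, $Ly=-m\theta^{-1/2}\Psi$, and the right-hand side is continuous with values in $H^{s-1}$. Hence $\vec y\in C([t_0,\infty);\HH^s)$, and
\begin{equation}\label{UZ}
U-Z=y+\theta^{-1/2}v\qquad\text{on }[t_0,T_v).
\end{equation}
Let $h'=\vec U(t_0)-X'$ on $\{T_v>t_0\}$, and $h'=0$ otherwise. This is an $\F_{t_0}$-measurable element of $\HH^s$.

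\smallskip\noindent
\emph{The nonlinearity.}
By \eqref{H1} and Lemmas \ref{L:prod} and \ref{L:Psi}, for almost every $t<T_v$ the sum in \eqref{veq} is the limit in $H^{-\al}$ of $H_k(\bP_Mu;\s_M(t,x))$. For $t\ge t_0$, Lemma \ref{L:cov} gives
\[
H_k(\bP_Mu;\s_M(t,x))=\theta^{k/2}H_k\Big(\bP_MU;\s_M(x)-\frac{\theta'}\theta\ee_M\Big).
\]
We expand by \eqref{H2} and let $M\to\infty$, using \eqref{UZ}, \eqref{binom}, and Lemma \ref{L:e}. In view of \eqref{conj}, $U$ solves \eqref{Lan} on $[t_0,T_v)$, with
\begin{equation}\label{coef}
F_t(q)=m(t)q+\theta(t)^{\frac{k-1}2}\sum_{0\le2i\le k}\frac{k!}{i!(k-2i)!}\Big(\frac{\theta'(t)\,\ee(t,x)}{2\theta(t)}\Big)^i\,\wick{q^{k-2i}} .
\end{equation}
In particular, $a_k=\theta^{(k-1)/2}$. The algebra $\CC^{1/2}$ acts boundedly on $Y$. Lemma \ref{L:e} thus shows that the coefficients in \eqref{coef} are continuous in $\CC^{1/2}$, with time derivatives in $L^1_{\rm loc}([t_0,\infty);Y)$.

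\smallskip\noindent
\emph{Global existence.}
If $\nu=1$, then $\theta-1$ and all its derivatives are $O(e^{-t})$. Since the bounds of Lemma \ref{L:e} are uniform in time, (A1) and (A2) hold on $[t_0,\infty)$, and $F_\infty(q)=\wick{q^k}$.

If $\nu=0$, we fix $T>t_0$ and modify the equation after time $T$. We replace $a_j(t)$ by $a_j(t\wedge T)$, and we extend $\gamma|_{[t_0,T]}$ to a positive continuous function equal to $1$ on $[T+1,\infty)$. Then (A1) and (A2) hold again.

In both cases, and for any $T>t_0$, uniqueness shows that $U$ coincides on $[t_0,T_v\wedge T)$ with the global solution of Proposition \ref{P:main} with datum $X'+h'$. By \eqref{UZ}, $\vec v$ is bounded in $\HH^s$ on this interval. Lemma \ref{L:loc}\,(i) gives $\PP(t_0<T_v\le T)=0$. Letting $t_0\to0$ and $T\to\infty$, we obtain $T_v=\infty$ almost surely.

By \eqref{H1}, $u_M-\bP_M\Psi$ solves \eqref{veq} with $H_j(\bP_M\Psi;\s_M(t,x))$ in place of $\Psi^{\diamond j}$. The convergence of $u_M$ therefore follows from Lemmas \ref{L:Psi} and \ref{L:loc}\,(ii). This proves Theorem \ref{T1}.

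\smallskip\noindent
\emph{Long-time behavior.}
Let $\nu=1$ and $t_0=1$, so that $\rho_\infty=\rho_{k+1}$. We have
\[
\vec u=\theta^{1/2}\vec U+(\theta^{1/2})'\,(0,U),\qquad\theta^{1/2}\to1,\qquad(\theta^{1/2})'\to0 .
\]
Proposition \ref{P:main} and Slutsky's lemma show that the law of $\vec u(t)$ converges weakly to $\rho_{k+1}$.

Finally, $m=O(e^{-t})$, and $\sup_t\E\|\Psi(t)\|_{H^{s-1}}<\infty$ by Lemma \ref{L:cov}. Hence $Ly\in L^1([1,\infty);H^{s-1})$ almost surely, and $\vec y$ is bounded in $\HH^s$. The logarithmic bound on $\vec v$ follows from \eqref{UZ} and Proposition \ref{P:main}. This proves Theorem \ref{T2}. \qed

\end{document}
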